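\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{problem}[subsection]{Problem}
\theoremstyle{definition}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{pg}[subsection]{}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Alt}{\mathfrak{A}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\NN}{\mathfrak{N}}
\newcommand{\Gb}{\overline{\Gamma}}
\newcommand{\Db}{\overline{\Delta}}
\newcommand{\ms}{\mathscr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}

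\title{A free normal subgroup of the \'etale fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be any smooth projective curve of genus at least $2$ over an algebraically closed field of odd characteristic. We prove that the \'etale covers of $X$ with full alternating or symmetric monodromy cut out a free profinite subgroup of $\pi_1(X)$ of countably infinite rank. Thus, up to a finite elementary abelian $2$-group, $\pi_1(X)$ is an extension of a product of alternating groups by a free profinite group, and every finite simple group is one of its composition factors. The same holds for tame fundamental groups of affine hyperbolic curves, and for arithmetic fundamental groups over number fields and over finite fields of odd characteristic. An appendix treats the stable classification of covers of surfaces in the form we need.
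\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic exponent $p$, with absolute Galois group $G_k$. Let $X/k$ be a hyperbolic curve: the complement of an \'etale divisor of degree $n$ in a smooth projective geometrically connected curve of genus $g$, where $2g-2+n>0$. Fix a geometric point $\bar x\to X$ and put
$$
\Gamma=\pi_1^t(X,\bar x),\qquad \Delta=\Ker(\Gamma\to G_k)=\pi_1^t(X_{\bar k},\bar x).
$$
The superscript indicates the tame fundamental group, which is the whole \'etale fundamental group when $X$ is projective.

The group $\Delta$ is topologically finitely generated, and its maximal prime-to-$p$ quotient has an explicit presentation \cite[XIII.2.12]{SGA1}. Lieblich and Olsson \cite{LO} study that presentation, together with its nilpotent and solvable quotients, by algebraic methods. It depends only on $g$ and $n$. The group $\Delta$ is much subtler in positive characteristic: over $\overline{\F}_p$ it determines a projective hyperbolic curve up to finitely many possibilities \cite{Tamagawa}. This paper is concerned with what the presentation leaves out.

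\begin{problem}\label{problem}
Describe the fundamental group of an arbitrary curve beyond its prime-to-$p$ quotient. From which finite simple groups is it built, and how are they put together?
\end{problem}

For projective $X$, the quotients of $\Delta$ with a normal Sylow $p$-subgroup are characterized in \cite{PS}, and $\Delta$ is known to be finitely presented \cite{ESS}. Formal patching produces many nonsolvable covers of generic or degenerating curves \cite{Saidi, Stevenson}. It gives no control over a given curve defined over $\overline{\F}_p$, where one can neither degenerate the curve nor add branch points. See \cite{HOPS} for a survey of the subject.

Call an open subgroup $\Gamma'\subset\Gamma$ of index $m\geq5$ \emph{full} if $\Delta$ acts on $\Gamma/\Gamma'$ through the alternating group $\Alt_m$ or the symmetric group $\Sym_m$. Let $\NN$ be the intersection of all full subgroups. It is a closed normal subgroup of $\Gamma$.

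\begin{thm}\label{T:free}
Suppose that $p\neq2$, and that $k$ is algebraically closed, finite, or a number field.
\begin{enumerate}
\item[$(i)$] The group $\NN$ is isomorphic to the free profinite group $\widehat F_\omega$ of countably infinite rank.
\item[$(ii)$] The group $\Gamma/\NN$ contains an infinite product $\prod_i\Alt_{m_i}$ of simple alternating groups as a closed normal subgroup. The quotient is an elementary abelian pro-$2$ group, and is finite if $k$ is algebraically closed or finite.
\end{enumerate}
\end{thm}

The model for this statement is the exact sequence
$$
1\to\widehat F_\omega\to G_\Q\to\prod_{m\geq2}\Sym_m\to1
$$
of Fried and V\"olklein \cite{FV}. Their theorem allows arbitrary ramification, whereas in Theorem \ref{T:free} the branch locus is fixed and may be empty. For instance, Theorem \ref{T:free} applies to the Galois group of the maximal unramified extension of any global function field of odd characteristic and genus at least $2$.

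We deduce it from the following existence theorem for covers.

\begin{thm}\label{T:embed}
Let $k$ be as in Theorem \ref{T:free}. Let $\alpha:\Gamma\to B$ and $\beta:G\to B$ be surjections, with $G$ finite. Then there are full subgroups $\Gamma'\subset\Gamma$ of arbitrarily large index which admit a surjection $\psi:\Gamma'\to G$ such that
$$
\beta\psi=\alpha|_{\Gamma'}\qquad\text{and}\qquad\psi(\Gamma'\cap\Delta\cap\Ker\alpha)=\Ker\beta.
$$
\end{thm}

Here $\beta$ need not split, and $p$ may divide the order of $G$. Over an arbitrary base field we obtain a solution of the unramified inverse Galois problem up to a wreath product.

\begin{thm}\label{T:wreath}
Let $k$ be any field with $p\neq2$, and let $G$ be a finite perfect group. For infinitely many $m$ there is a homomorphism $\Gamma\to G^m\rtimes\Sym_m$ under which the image of $\Delta$ contains $G^m\rtimes\Alt_m$.
\end{thm}

Some hypothesis on $G$ is needed, since both wreath products surject onto the abelianization of $G$.

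\begin{cor}\label{C:factors}
If $p\neq2$, then every finite simple group is a composition factor of $\Delta$, and indeed of every infinite closed normal subgroup of $\Delta$.
\end{cor}

As far as we know, it was open even whether a given sporadic group of order divisible by $p$ is a composition factor of $\Delta$ for every curve over $\overline{\F}_p$.

All of these results come from one construction. Let $C\to Y$ be an \'etale cover of projective curves, and let $L$ be a nonabelian simple group of order prime to $p$. As $y$ moves in $Y$, the $L$-covers of $C$ branched along the fiber $C_y$ form a finite \'etale cover $E$ of $Y$. The automorphisms of $C/Y$ and the outer automorphisms of $L$ give a group $D$ acting on $E$, and the order of $D$ may well be divisible by $p$. We discard the degenerate $L$-covers and show that, if $Y$ has large genus, then $E\to E/D$ is a connected $D$-torsor while $E/D\to Y$ has full monodromy (\S\S\ref{S:generic}--\ref{S:hurwitz}). So a group which was buried arbitrarily deep in $\pi_1(Y)$ reappears directly beneath an alternating or symmetric quotient. The construction is canonical, and this lets us descend it from a large Galois cover $Y$ to the curve $X$ (\S\ref{S:descent}).

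\begin{rem}
Moving a branch point along a complete curve is the device of Kodaira and Parshin. Lawrence and Venkatesh \cite[\S8]{LV} compute the monodromy of such a family by using the normality of the point-pushing subgroup, as we do. The route to alternating monodromy through stable transitivity and Hall's lemma is that of Dunfield and Thurston \cite{DT}. Roberts and Venkatesh \cite{RV} combine alternating Hurwitz monodromy with good reduction, and the word ``full'' is theirs. The idea of solving embedding problems by a torsor between two Hurwitz spaces is due to Fried and V\"olklein \cite{FV}.
\end{rem}

\begin{rem}
Over an algebraically closed field of characteristic $0$, Theorem \ref{T:free} belongs to the known theory of normal subgroups of free profinite groups and of surface groups \cite{Melnikov, Zalesskii}. For affine curves in positive characteristic with \emph{wild} ramification allowed, free normal subgroups were found by Kumar \cite{Kumar} and by Pacheco, Stevenson and Zalesskii \cite{PSZ}, and Harbater and Stevenson \cite{HS} solved embedding problems over open subgroups. Those arguments depend on wild ramification, and do not apply to projective curves or to tame covers.
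\end{rem}

\begin{rem}
Our method does not reach characteristic $2$, because there is no nonabelian simple group of odd order. Nor does it decide which simple groups are quotients of $\Delta$ itself. In contrast with \cite{LO}, we freely use the comparison with topology over $\C$. The classification of finite simple groups is used once, through the list of highly transitive groups.
\end{rem}

\begin{notation}
Homomorphisms of profinite groups are continuous. A composition factor of a profinite group is a composition factor of one of its finite quotients. We write $N_H(K)$ for the normalizer of $K$ in $H$.

Assume from now on that $p\neq2$. Put $L=\mathrm{SL}_2(\F_8)$ if $p\neq3,7$, and let $L$ be the Suzuki group $\mathrm{Sz}(32)$ if $p=3$ or $7$. These groups have orders $2^3\cdot3^2\cdot7$ and $2^{10}\cdot5^2\cdot31\cdot41$. We use only the following properties \cite{Atlas}: the group $L$ is nonabelian simple of order prime to $p$, it has a single conjugacy class of involutions, and $H_2(L,\Z)=0$.
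\end{notation}

\section{Generic homomorphisms}\label{S:generic}

\begin{pg}\label{P:setup}
This section and the next are topological. Fix a finite group $H$ and a subgroup $K$, and put
$$
T=H/K,\qquad D=N_H(K)/K\times\Out(L).
$$
Let $Y$ be a closed connected oriented surface of genus $h$, let $W\to Y$ be a connected Galois covering with group $H$, and put $C=W/K$. For a point $y\in Y$, let $F=\pi_1(Y-\{y\})$, and let $\partial\in F$ be a simple loop around $y$. The covering $W$ defines a surjection $\varphi:F\to H$ with $\varphi(\partial)=1$. The groups
$$
F_W=\Ker\varphi\qquad\text{and}\qquad F_C=\varphi^{-1}(K)
$$
are the fundamental groups of $W-W_y$ and $C-C_y$. For each $t\in T$ choose $s_t\in F$ with $\varphi(s_t)\in t$. The elements $s_t^{-1}\partial s_t$ of $F_C$ are loops around the points of $C_y$.

A homomorphism $\omega:F_C\to L$ is \emph{generic} if
\begin{enumerate}
\item[(a)] $\omega(s_t^{-1}\partial s_t)$ has order $2$ for every $t\in T$, and
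\item[(b)] the homomorphism $F_W\to L^T$, $x\mapsto(\omega(s_t^{-1}xs_t))_{t\in T}$, is surjective.
\end{enumerate}
These conditions do not depend on the choice of the $s_t$. Let $E_y$ be the finite set of generic homomorphisms modulo conjugation by $L$. The group $D$ acts on $E_y$. Its first factor acts through conjugation on $F_C$, that is, through the automorphisms of $C$ over $Y$, and its second factor acts on the target. Call a tuple of elements of $E_y$ \emph{independent} if its entries lie in pairwise distinct $D$-orbits.

We recall Hall's lemma \cite{Hall}: finitely many surjections from a group onto $L$ define a surjection onto the corresponding power of $L$ if and only if their kernels are pairwise distinct.
\end{pg}

\begin{lem}\label{L:generic}
For generic $\omega$ put $M_\omega=F_W\cap\Ker\omega$.
\begin{enumerate}
\item[$(i)$] Two generic homomorphisms $\omega$ and $\omega'$ lie in the same $D$-orbit if and only if $M_\omega$ and $M_{\omega'}$ are conjugate in $F$.
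\item[$(ii)$] The action of $D$ on $E_y$ is free.
\end{enumerate}
\end{lem}

\begin{proof}
The group $F_C$ normalizes $M_\omega$, and by (b) the groups $s_tM_\omega s_t^{-1}$ are pairwise distinct. Hence $N_F(M_\omega)=F_C$.

The ``only if'' part of (i) is clear. Suppose that $sM_\omega s^{-1}=M_{\omega'}$. Taking normalizers, we see that $s$ normalizes $F_C$, so $\varphi(s)\in N_H(K)$. After translating $\omega$ by this element we may assume that $M_\omega=M_{\omega'}$. Both homomorphisms map $F_W$ onto $L$, so after applying an automorphism of $L$ we may assume that they agree on $F_W$. For $x\in F_C$ and $z\in F_W$ we then have $\omega(xzx^{-1})=\omega'(xzx^{-1})$. Thus $\omega(x)$ and $\omega'(x)$ induce the same inner automorphism of $L$, and $\omega=\omega'$.

For (ii), suppose that $(\nu,\theta)\in D$ fixes the class of $\omega$. A lift of $\nu$ to $F$ normalizes $M_\omega$, so $\nu=1$. Since $\omega$ is surjective, it follows that $\theta=1$.
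\end{proof}

\begin{pg}\label{P:shapiro}
For $r\geq1$ put $G_r=(L^r)^T\rtimes H$. A homomorphism $\omega:F_C\to L^r$ induces a lift $\Ind\omega:F\to G_r$ of $\varphi$, given by
$$
x\mapsto(f_x,\varphi(x)),\qquad f_x(t)=\omega\bigl(s_t^{-1}\,x\,s_{\varphi(x)^{-1}t}\bigr).
$$
Conversely, a lift $x\mapsto(f_x,\varphi(x))$ gives the homomorphism $x\mapsto f_x(K)$ on $F_C$. By the nonabelian form of Shapiro's lemma, these are inverse bijections between homomorphisms $F_C\to L^r$ modulo conjugation by $L^r$ and lifts of $\varphi$ modulo conjugation by $(L^r)^T$.

A lift is surjective if and only if it maps $F_W$ onto $(L^r)^T$. If $\omega=(\omega_1,\dots,\omega_r)$, then the coordinates of $\Ind\omega$ on $F_W$ are the maps $x\mapsto\omega_i(s_t^{-1}xs_t)$. Hall's lemma and Lemma \ref{L:generic}(i) therefore give the following.
\end{pg}

\begin{lem}\label{L:tuples}
Induction is a bijection from the set of independent $r$-tuples in $E_y$ to the set of $(L^r)^T$-conjugacy classes of surjective lifts $\Phi:F\to G_r$ of $\varphi$ for which all $r|T|$ coordinates of $\Phi(\partial)$ have order $2$.\qed
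\end{lem}

\section{Moving the branch point}\label{S:push}

\begin{pg}
Identify the complement of a small open disc around $y$ with the standard surface $\Sigma_h$ of genus $h$ with one boundary component. We use the notation of Paragraph \ref{P:app}. Thus $F=F_h$, and the mapping class group $\Mod_h$ acts on $F$, fixing $\partial$. Put
$$
\Lambda=\{\lambda\in\Mod_h:\varphi\circ\lambda=\varphi\}.
$$
This group acts on $E_y$ by $\omega\mapsto\omega\circ\lambda^{-1}$. The action commutes with $D$, and the bijection of Lemma \ref{L:tuples} is $\Lambda$-equivariant.

Pushing $y$ along a loop $\gamma\in\pi_1(Y,y)$ gives an element of $\Mod_h$, well defined up to a power of the boundary twist \cite[\S4.2]{FM}. It acts on $\pi_1(Y,y)$ as conjugation by $\gamma^{\pm1}$. Let $P\subset\Mod_h$ be generated by the boundary twist and the pushes along loops in $\pi_1(W)\subset\pi_1(Y,y)$. Then $P\subset\Lambda$. Moreover $P$ is normal in $\Lambda$, because the conjugate by $\lambda$ of the push along $\gamma$ is the push along $\lambda(\gamma)$. The boundary twist is conjugation by $\partial^{\pm1}\in F_W$, so it acts trivially on $E_y$.

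As $y$ varies, the surfaces $C-C_y$ form a fiber bundle over $Y$, so the sets $E_y$ form a covering space of $Y$. An isotopy of $Y$ which moves $y$ along $\gamma$ lifts to $C$, and if $\gamma\in\pi_1(W)$ the lifted isotopy returns every point of $C_y$ to its starting place. Hence the image of $P$ in the permutation group of $E_y$ is the image of $\pi_1(W)$ under the monodromy of this covering.
\end{pg}

\begin{prop}\label{P:monodromy}
For every $m_0$ there is an integer $h_0$, depending only on $L$, $H$, $K$ and $m_0$, such that the following hold when $h\geq h_0$.
\begin{enumerate}
\item[$(i)$] The set $E_y/D$ has $m\geq m_0$ elements, and $P$ acts on it through a group containing $\Alt_m$.
\item[$(ii)$] The group $P$ acts transitively on the set of independent pairs in $E_y$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $m_0\geq6$. Fix an involution $c\in L$, and write $\mathbf c\in(L^r)^T$ for the element with all coordinates equal to $c$.

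We first construct independent $r$-tuples for $r\leq m_0$. Since $(L^r)^T$ is perfect, for some $j$ there is a surjection $\Phi_1:F_j\to(L^r)^T$ with boundary value $\mathbf c$: use handles of the form $(a,1)$ to generate the group, and further handles to write $\mathbf c$ as a product of commutators. If $h$ is large, repeated use of Lemma \ref{L:destab} lets us choose the identification with $\Sigma_h$ so that $\varphi=\varphi_0\oplus u^{j+1}$, with $\varphi_0$ surjective. Regarding $H$ as a subgroup of $G_r$, we obtain a surjective lift
\begin{equation}\label{E:example}
\Phi=\varphi_0\oplus\Phi_1\oplus u:F\to G_r
\end{equation}
with $\Phi(\partial)=\mathbf c$. By Lemma \ref{L:tuples} with $r=m_0$, we have $m\geq m_0$.

Next we show that $\Lambda$ is transitive on independent $6$-tuples. All involutions of $L$ are conjugate, so two such tuples are represented by surjective lifts $\Phi,\Phi':F\to G_6$ of $\varphi$ with $\Phi(\partial)=\Phi'(\partial)=\mathbf c$. The group $(L^6)^T$ has trivial $H_1$ and $H_2$ by the K\"unneth formula. Hence $H_2(G_6,\Z)\to H_2(H,\Z)$ is an isomorphism by the Hochschild--Serre spectral sequence. If $h$ is large, Proposition \ref{P:stable} gives $\lambda\in\Mod_h$ with $\Phi'=\Phi\circ\lambda$. Projecting to $H$ shows that $\lambda\in\Lambda$.

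In particular $\Lambda$ is $6$-transitive on $E_y/D$. A finite $6$-transitive group is alternating or symmetric \cite[\S5]{Cameron}. Since $P$ is normal in $\Lambda$, statement (i) will follow once we know that $P$ acts nontrivially on $E_y/D$.

To see this, take $\Phi=\Ind\omega$ as in (\ref{E:example}), with $r=1$. The surface $Y$ is the union of a subsurface $\Sigma'$ of genus $h-1$, on whose fundamental group $\Phi$ is already surjective, and a one-holed torus which contains $y$ and over which $W$ is trivial. Move the base point to the boundary of $\Sigma'$. In the torus choose a nonseparating simple loop $a$ through $y$, and a based loop $b$ which avoids $y$ and crosses $a$ once. The push $\lambda$ along $a$ lies in $P$. It is the identity on $\Sigma'$, and it multiplies $b$ by a conjugate of $\partial^{\pm1}$. So $\Phi$ and $\Phi\circ\lambda$ agree on $\pi_1(\Sigma')$ but differ on $b$. They cannot differ by an automorphism of $G_1$, and therefore they have different kernels. But the kernel of $\Ind\omega$ is the intersection of the conjugates of $M_\omega$, which depends only on the $D$-orbit of $\omega$. Thus $\lambda$ moves that orbit, and (i) is proved.

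For (ii), let $(e_1,e_2)$ be an independent pair and let $d\in D$. By (i) there is $s\in P$ such that $(e_1,e_2,se_1,se_2)$ is independent. Choose $\lambda\in\Lambda$ carrying this tuple to $(de_1,e_2,se_1,se_2)$. Then $\lambda s^{-1}\lambda^{-1}s$ lies in $P$ and carries $(e_1,e_2)$ to $(de_1,e_2)$. The same argument applies to the second entry. Since $P$ is doubly transitive on $E_y/D$, this proves (ii).
\end{proof}

\section{Hurwitz curves}\label{S:hurwitz}

\begin{pg}\label{P:hurwitz}
Let $S$ be a noetherian scheme on which $|L|$ is invertible. Let $Y\to S$ be a smooth proper curve and $W\to Y$ an \'etale $H$-torsor, and assume that $W$ has geometrically connected fibers over $S$. We make no assumption on the order of $H$. Put $C=W/K$, and let
$$
f:(C\times_SY)-C\longrightarrow Y
$$
be the second projection, where $C$ is embedded as the graph of $C\to Y$. The graph is a divisor which is finite \'etale over $Y$. By \cite[XIII.2.9]{SGA1}, for the complement of a relative normal crossings divisor in a smooth proper family and a finite group of invertible order, the sheaf $R^1f_*L$ is locally constant and finite, and its formation commutes with base change. It is therefore represented by a finite \'etale $Y$-scheme $\ms E$. If $y$ is a geometric point of $Y$ lying over $s\to S$, then $\ms E_y$ is the set of isomorphism classes of $L$-torsors on $C_s-C_y$.

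Consider the following conditions on such a torsor.
\begin{enumerate}
\item[(a)] Its inertia groups at all points of $C_y$ have order $2$.
\item[(b)] The product of its pullbacks along the $|T|$ distinct $Y$-morphisms $W\to C$ is a connected $L^T$-torsor on $W_s-W_y$.
\end{enumerate}
Both are open and closed conditions on $\ms E$. For (a), a section of $\ms E$ is \'etale locally represented by a torsor, whose ramification indices are locally constant by the relative Abhyankar lemma \cite[XIII.5.5]{SGA1}. For (b), let $f'$ be the analogue of $f$ for $W$. The disconnected torsors form the union of the images of the maps $R^1f'_*L'\to R^1f'_*(L^T)$, where $L'$ runs over the proper subgroups of $L^T$. These are maps of finite \'etale $Y$-schemes, so their images are open and closed.

Let $E\subset\ms E$ be the subscheme defined by (a) and (b). It is finite \'etale over $Y$, its formation commutes with base change in $S$, and $D$ acts on it over $Y$.
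\end{pg}

\begin{prop}\label{P:geometric}
Suppose that $S$ is the spectrum of a field and that $Y$ has genus at least the integer $h_0$ of Proposition \ref{P:monodromy}. Then $D$ acts freely on each geometric fiber $E_y$, and $E_y/D$ has $m\geq m_0$ elements. The geometric fundamental group of $Y$ acts on $E_y/D$ through a group containing $\Alt_m$, and it acts transitively on the independent pairs in $E_y$.
\end{prop}

\begin{proof}
We may assume that the field is algebraically closed. If its characteristic is positive, lift $Y$ to a smooth proper curve $\ms Y$ over the Witt vectors \cite[III.7.4]{SGA1}. The fundamental group of the special fiber maps isomorphically to $\pi_1(\ms Y)$, and that of the geometric generic fiber maps onto it \cite[X.2]{SGA1}. So $W$ lifts, with geometrically connected fibers, and Paragraph \ref{P:hurwitz} gives a finite \'etale $\ms Y$-scheme with an action of $D$. Its restrictions to the two geometric fibers of $\ms Y$ have the same underlying $D$-set and the same monodromy group. This reduces us to characteristic $0$, and then by the Lefschetz principle to the field $\C$.

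Over $\C$, a local section of $\ms E$ is given by a torsor, hence by a topological covering of the corresponding family of surfaces $C-C_y$. By the Riemann existence theorem \cite[XII.5.1]{SGA1}, this identifies $E(\C)$ with the covering space considered in \S\ref{S:push}. Now apply Lemma \ref{L:generic} and Proposition \ref{P:monodromy}.
\end{proof}

\begin{pg}\label{P:functorial}
We will need the functoriality of $E$. Suppose that $S$ is the spectrum of a field $k'$. Let $\widehat H$ be a group containing $H$ as a normal subgroup, and suppose that the action of $H$ on $W$ extends to an action of $\widehat H$ by automorphisms which are semilinear over $k'$. Then $N_{\widehat H}(K)/K$ acts compatibly on $C$ and on $Y$. It acts diagonally on $C\times_{k'}Y$, preserving the graph. By transport of structure, the group
$$
\widehat D=N_{\widehat H}(K)/K\times\Out(L)
$$
acts on $E$. This action extends that of $D$, and it covers the action of $\widehat H/H$ on $Y$.
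\end{pg}

\section{Descent to $X$}\label{S:descent}

\begin{pg}\label{P:level}
We return to the hyperbolic curve $X$ over an arbitrary field $k$ with $p\neq2$. Fix an open subgroup $\Delta_0\subset\Delta$, normal in $\Gamma$, such that the smooth compactification $Y_0$ of the corresponding cover of $X_{\bar k}$ has genus at least $2$. Every sufficiently small open subgroup of $\Delta$ satisfies the condition on the genus, because the presentation of the prime-to-$p$ quotient provides one cover of genus at least $2$.

The kernel of $\Delta_0\to\pi_1(Y_0)$ is generated by the inertia subgroups of $\Delta_0$, so it is normal in $\Gamma$. Dividing by it, we obtain groups
$$
\Pi=\pi_1(Y_0)\ \subset\ \Db\ \subset\ \Gb,
$$
with $\Pi$ open in $\Db$ and normal in $\Gb$. We identify open subgroups of $\Gb$ with their preimages in $\Gamma$.

Every open subgroup of $\Pi$ contains one which is normal in $\Gb$, and therefore has open normalizer in $\Gb$. The next proposition transfers a solution of an embedding problem from such a normalizer to a full subgroup.
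\end{pg}

\begin{prop}\label{P:transfer}
Let $U\subset\Pi$ be an open subgroup whose normalizer $\Theta$ in $\Gb$ satisfies $\Theta\Pi=\Gb$. Let $\chi:\Theta\to G$ be a surjection onto a finite group, with $\chi(U)=1$. Put $Q=\chi(\Theta\cap\Pi)$, and let $\alpha$ be the composite
$$
\Gb\to\Gb/\Pi\simeq\Theta/(\Theta\cap\Pi)\to G/Q.
$$
For every $m_0$ there are an open subgroup $\Gamma'\subset\Gb$ of index $m\geq m_0$ and a surjection $\psi:\Gamma'\to G$ with the following properties.
\begin{enumerate}
\item[$(i)$] The group $\Pi$ acts on $\Gb/\Gamma'$ through a group containing $\Alt_m$.
\item[$(ii)$] The map $\psi$ lifts $\alpha|_{\Gamma'}$, and $\psi(\Gamma'\cap\Pi)=Q$.
\item[$(iii)$] If $Q=G$, then $\Pi$ acts transitively on the pairs of points of $\Gb/\Ker\psi$ which have distinct images in $\Gb/\Gamma'$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $m_0\geq6$. Choose an open subgroup $U_0\subset U$ which is normal in $\Gb$, and put $H=\Pi/U_0$ and $K=U/U_0$. Let $h_0$ be the integer attached to these groups by Proposition \ref{P:monodromy}.

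For a prime $\ell$ not dividing $p|H|$, put
$$
\Pi_Y=\Ker(\Pi\to\Pi^{\mathrm{ab}}/\ell),\qquad\Pi_W=\Pi_Y\cap U_0.
$$
These subgroups are normal in $\Gb$. Since $\Pi_Y$ and $U_0$ have coprime indices, $\Pi_YU_0=\Pi$, and so $\Pi_Y/\Pi_W=H$. Choose $\ell$ so large that the \'etale cover of $Y_0$ defined by $\Pi_Y$ has genus at least $h_0$.

Choose an open normal subgroup $V\subset\Gb$ with $V\subset\Ker\chi$ and $V\cap\Db\subset\Pi_W$. The open normal subgroups $V\Pi_W$ and $V\Pi_Y$ define connected Galois covers of $X$, with groups
$$
\widehat H=\Gb/V\Pi_W\qquad\text{and}\qquad A=\Gb/V\Pi_Y.
$$
These two subgroups meet $\Db$ in $\Pi_W$ and $\Pi_Y$, and they have the same image in $G_k$. The two covers therefore have the same field of constants $k'$. Their compactifications $W$ and $Y$ are smooth (by Abhyankar's lemma) and geometrically connected over $k'$. The map $W\to Y$ is an \'etale $H$-torsor, and the geometric fundamental group of $Y$ is $\Pi_Y$. Let $E\to Y$ be the associated cover from Paragraph \ref{P:hurwitz}, with the action of $\widehat D$ from Paragraph \ref{P:functorial}.

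The identifications $V\Pi_Y/V\Pi_W=\Pi_Y/\Pi_W=\Pi/U_0$ respect conjugation by $\Gb$, so
$$
N_{\widehat H}(K)=\Theta/V\Pi_W.
$$
Since $\Theta$ contains $U_0$, we have $\Theta\Pi_Y=\Theta\Pi=\Gb$. This gives an exact sequence
$$
1\to D\to\widehat D\to A\to1.
$$
The map $\alpha$ is trivial on $V$ and on $\Pi$, so it factors through $A$. The map $\chi$ is trivial on $V$ and on $U$, so it induces a homomorphism $\hat\chi:\widehat D\to G$, trivial on $\Out(L)$, which lifts $A\to G/Q$. Moreover
$$
\hat\chi(D)=\chi(\Theta\cap\Pi_Y)=Q,
$$
because $\Theta\cap\Pi=U_0\,(\Theta\cap\Pi_Y)$.

The part of $E$ lying over $X$ is a finite \'etale tame cover of $X$. Let $\Omega$ be its fiber over $\bar x$. Since $E$ is geometrically \'etale over $Y_0$, the action of $\Gamma$ on $\Omega$ factors through $\Gb$. It commutes with the action of $\widehat D$, which we now write on the right. The fiber of $Y$ over $\bar x$ is the set $A$, on which $\Gb$ acts by left translations and the Galois group acts by right translations. The projection $\Omega\to A$ respects both actions. Its fiber over $1$ is a geometric fiber $E_y$ of $E\to Y$. By Proposition \ref{P:geometric} and the exact sequence above, $\widehat D$ acts freely on $\Omega$, and
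$$
\Omega/\widehat D=E_y/D
$$
as $\Pi_Y$-sets.

Choose $e\in E_y$, and let $\Gamma'\subset\Gb$ be the stabilizer of $e\widehat D$. Proposition \ref{P:geometric} shows that $\Gb/\Gamma'=\Omega/\widehat D$ and that (i) holds. The formula $\gamma e=e\,\delta(\gamma)$ defines a homomorphism $\delta:\Gamma'\to\widehat D$ lifting the projection $\Gamma'\to A$. Since $\Pi_Y$ is transitive on $E_y$, we have $\delta(\Gamma'\cap\Pi_Y)=D$. Hence $\psi=\hat\chi\delta$ satisfies (ii). It is surjective, because $\Gamma'\Pi=\Gb$ by (i).

Finally, $\Gb/\Ker\psi=\Omega/\Ker\hat\chi$. If $Q=G$, then $\widehat D=D\cdot\Ker\hat\chi$, so this set is a quotient of $E_y$. Thus (iii) follows from the transitivity of $\Pi_Y$ on independent pairs.
\end{proof}

The case $U=\Pi$, $G=1$ requires no input, and gives the following.

\begin{cor}\label{C:start}
For arbitrarily large $d$ there is a homomorphism $\rho:\Gb\to\Sym_d$ with $\rho(\Pi)\supset\Alt_d$.\qed
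\end{cor}

In the next two sections we use $\rho$ to produce the input for a second application of Proposition \ref{P:transfer}.

\section{Proof of Theorem \ref{T:wreath}}\label{S:wreath}

\begin{lem}\label{L:frucht}
Let $G$ be a finite group. For all sufficiently large $d$ there are a subgroup $R\subset\Alt_d$ and a surjection $N_{\Sym_d}(R)\to G$ whose kernel contains $R$ and a transposition.
\end{lem}

\begin{proof}
By Frucht's theorem \cite{Frucht}, $G$ is the automorphism group of a finite simple graph. Let $R$ be a product of copies of $\Alt_5$, one for each vertex. Let it act on a set of $d$ points as follows. For each vertex there is an orbit of $5$ points, on which the corresponding factor acts naturally. For each edge there is an orbit of $25$ points, namely the product of the orbits attached to its two ends. The remaining points, of which there are at least two, are fixed. As $R$ is perfect, it lies in $\Alt_d$.

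The normalizer of $R$ permutes its simple factors and its orbits. Two vertices are adjacent exactly when their factors both act nontrivially on some orbit. We therefore get a homomorphism $N_{\Sym_d}(R)\to G$. It is surjective, because an automorphism of the graph induces a permutation of the $d$ points which normalizes $R$. Its kernel contains $R$ and the transposition of two fixed points.
\end{proof}

\begin{pg}
Let $G$ be perfect. Choose $\rho$ as in Corollary \ref{C:start} and $R$ as in the lemma, and put $U=\Pi\cap\rho^{-1}(R)$. Then $\rho(U)=R$, so the normalizer of $U$ is $\Theta=\rho^{-1}(N_{\Sym_d}(R))$. Let $\chi:\Theta\to G$ be the induced map. Since the kernel in the lemma contains a transposition, we have $N_{\Sym_d}(R)\,\Alt_d=\Sym_d$, and $N_{\Alt_d}(R)$ maps onto $G$. Hence $\Theta\Pi=\Gb$ and $\chi(\Theta\cap\Pi)=G$.

Apply Proposition \ref{P:transfer}, with $m\geq7$ so large that $|\Alt_{m-2}|>|G|^2$. The group $G$ acts freely on the right on $\Gb/\Ker\psi$, with $m$ orbits, and this action commutes with $\Gb$. We obtain a homomorphism $\Gamma\to G^m\rtimes\Sym_m$. Let $P$ now denote the image of $\Pi$, and put $P_0=P\cap G^m$. The image of $P$ in $\Sym_m$ contains $\Alt_m$, so it suffices to prove that $P_0=G^m$.

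For $i\neq j$, let $P_{ij}\subset P$ be the stabilizer of both indices. By Proposition \ref{P:transfer}(iii), its projection to the coordinates $i$ and $j$ is a surjection onto $G\times G$. The image of $P_0$ is a normal subgroup of $G\times G$. The quotient by this subgroup is perfect, has order at most $|G|^2$, and is a quotient of $P_{ij}/P_0$, which is $\Alt_{m-2}$ or $\Sym_{m-2}$. It is therefore trivial, and $P_0$ surjects onto every pair of coordinates.

Fix $i$. For each $j\neq i$, the subgroup of $P_0$ with trivial $j$-th coordinate surjects onto the $i$-th coordinate. The iterated commutator of these $m-1$ subgroups is contained in the $i$-th factor of $G^m$, and it equals that factor because $G$ is perfect. Hence $P_0=G^m$.\qed
\end{pg}

\section{Proof of Theorem \ref{T:embed}}\label{S:embed}

In this section $k$ is algebraically closed, finite, or a number field. To take a nontrivial quotient $B$ into account, we must be able to prescribe the normalizer $\Theta$ exactly.

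\begin{pg}\label{P:eigen}
By a \emph{level} we mean an open subgroup $\Pi_1\subset\Pi$ which is normal in $\Gb$. It is the fundamental group of a projective curve $Y_1/\bar k$ of genus $g_1\geq2$. Let $\Pi_1^\vee$ be the group of characters $\Pi_1\to\Q/\Z$ of order prime to $p$. It is a divisible group, on which $\Gb$ acts by conjugation.

Let $q$ be a positive integer prime to $p$, and let $\Pi_1(q)$ be the common kernel of the characters in $\Pi_1^\vee[q]$. This is again a level. Let $\ell\neq p$ be a prime with $\ell\equiv1\pmod q$, and fix an isomorphism $\frac1q\Z/\Z\simeq\mu_q(\F_\ell)$. The action of the abelian group $\Pi_1/\Pi_1(q)$ gives an eigenspace decomposition
\begin{equation}\label{E:eigen}
\Pi_1(q)^\vee[\ell]=\bigoplus_{\lambda\in\Pi_1^\vee[q]}V_\lambda,
\end{equation}
and $\gamma V_\lambda=V_{\gamma\lambda}$ for $\gamma\in\Gb$. Every $V_\lambda$ is nonzero. Indeed, it is the first cohomology group of a rank one local system of $\F_\ell$-vector spaces on $Y_1$, and such a local system has Euler characteristic $2-2g_1<0$.
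\end{pg}

\begin{lem}\label{L:faithful}
Let $\Theta\subset\Gb$ be an open subgroup. For every sufficiently small level $\Pi_1$ there is an integer $q$ prime to $p$ such that the kernel of the action of $\Gb$ on $\Pi_1^\vee[q]$ is contained in $\Theta$.
\end{lem}

\begin{proof}
Let $Z(\Pi_1)$ be the kernel of the action of $\Gb$ on $\Pi_1^\vee$. If $\Pi_2\subset\Pi_1$, then $Z(\Pi_2)\subset Z(\Pi_1)$. Indeed, for $\gamma\in Z(\Pi_2)$ the divisible group $(\gamma-1)\Pi_1^\vee$ lies in the finite kernel of $\Pi_1^\vee\to\Pi_2^\vee$, so it vanishes. By compactness it suffices to prove that the intersection $Z$ of all the $Z(\Pi_1)$ is trivial.

The automorphism group of a curve of genus at least $2$ acts faithfully on its Jacobian \cite[1.13]{DM}, hence on its prime-to-$p$ torsion. Applying this to the action of $\Db/\Pi_1$ on $Y_1$, we find that $Z(\Pi_1)\cap\Db=\Pi_1$. Thus $Z\cap\Db=1$. So the normal subgroup $Z$ commutes with $\Db$, and it embeds in $G_k$ as a normal subgroup. This finishes the proof if $k$ is algebraically closed.

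Suppose that $k$ is finite. For every $q$ prime to $p$, the group $Z$ acts trivially on $H^1(Y_0,\Z/q)$, and hence by cup product on $H^2(Y_0,\Z/q)=\Z/q(-1)$. Since $G_k$ acts faithfully on the roots of unity, $Z=1$.

Suppose that $k$ is a number field. Some open subgroup of $\Gb$ is the arithmetic fundamental group of a model of $Y_0$ over a finite extension $k'$ of $k$. By a theorem of Hoshi and Mochizuki \cite[Theorem C]{HM}, the outer Galois action on the geometric fundamental group of a hyperbolic curve over a number field is faithful. Hence $Z$ meets this open subgroup trivially, and so it is finite. The absolute Galois group of a number field has no nontrivial finite normal subgroup, so again $Z=1$.
\end{proof}

\begin{lem}\label{L:normalizer}
Every open subgroup $\Theta\subset\Gb$ is the normalizer of arbitrarily small open subgroups of $\Pi$.
\end{lem}

\begin{proof}
Choose $\Pi_1$ and $q$ as in Lemma \ref{L:faithful}, with $\Pi_1$ as small as we like, and put $\Pi_2=\Pi_1(q)$. Choose pairwise distinct primes $\ell_\lambda\neq p$, all congruent to $1$ modulo $q$, indexed by $\lambda\in\Pi_1^\vee[q]$. For each $\lambda$ choose a nonzero element $\mu_\lambda$ of the $\lambda$-eigenspace in $\Pi_2^\vee[\ell_\lambda]$, and put $\mu=\sum_\lambda\mu_\lambda$. An element of $\Gb$ which fixes $\mu$ fixes each of its primary components $\mu_\lambda$, and therefore fixes each $\lambda$. So the stabilizer of $\mu$ is contained in $\Theta$.

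Let $q'$ be the order of $\mu$, put $\Pi_3=\Pi_2(q')$, and choose a prime $\ell\neq p$ congruent to $1$ modulo $q'$. In the decomposition (\ref{E:eigen}) of $\Pi_3^\vee[\ell]$, consider the subspace $\bigoplus_{\nu\in\Theta\mu}V_\nu$. Let $U\subset\Pi_3$ be the common kernel of its elements. An element $\gamma\in\Gb$ normalizes $U$ if and only if it preserves this subspace. Since all eigenspaces are nonzero, this happens if and only if $\gamma$ preserves the orbit $\Theta\mu$. As the stabilizer of $\mu$ lies in $\Theta$, the last condition is equivalent to $\gamma\in\Theta$.
\end{proof}

\begin{pg}
We now prove Theorem \ref{T:embed}. In Paragraph \ref{P:level} choose $\Delta_0$ inside $\Ker\alpha$, so that $\alpha$ factors through $\Gb/\Pi$. Choose $\rho:\Gb\to\Sym_d$ as in Corollary \ref{C:start}, with $d$ so large that $G$ embeds in $\Alt_{d-2}$. Fix such an embedding, and let $\tau$ be the transposition of the last two letters. Define an open subgroup
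$$
\Theta=\{\gamma\in\Gb:\rho(\gamma)=a\tau^i\text{ for some }a\in G,\ i\in\Z/2,\text{ with }\beta(a)=\alpha(\gamma)\},
$$
and a homomorphism $\chi:\Theta\to G$ by $\chi(\gamma)=a$. Thus $\beta\chi=\alpha|_\Theta$.

Let $\gamma\in\Gb$, and let $a\in G$ be any element with $\beta(a)=\alpha(\gamma)$. Choose $i$ so that $\rho(\gamma)^{-1}a\tau^i$ is even, and write this permutation as $\rho(x)$ with $x\in\Pi$. Then $\gamma x\in\Theta$ and $\chi(\gamma x)=a$. This shows that $\Theta\Pi=\Gb$ and that $\chi$ is surjective. The case $\gamma=1$ shows that $\chi(\Theta\cap\Pi)=\Ker\beta$.

By Lemma \ref{L:normalizer}, $\Theta$ is the normalizer of an open subgroup $U$ of $\Pi\cap\Ker\chi$. Proposition \ref{P:transfer} now gives full subgroups $\Gamma'$ of arbitrarily large index and surjections $\psi:\Gamma'\to G$ lifting $\alpha$, with $\psi(\Gamma'\cap\Delta_0)=\Ker\beta$. Since $\Delta_0\subset\Delta\cap\Ker\alpha$, the theorem follows.\qed
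\end{pg}

\begin{rem}
Theorem \ref{T:embed} is false without some hypothesis on $k$. For a constant curve over $\C(t)$ we have $\Gamma=\Delta\times G_k$, and every full subgroup contains $G_k$, because $\Alt_m$ has trivial centralizer in $\Sym_m$. So $\psi(G_k)$ must commute with $\Ker\beta$. This is impossible if $G=\Sym_3$ and $B$ is a quotient of $G_k$ of order $2$.
\end{rem}

\section{Deduction of Theorem \ref{T:free} and Corollary \ref{C:factors} from Theorem \ref{T:embed}}

\begin{pg}\label{P:product}
We begin with Theorem \ref{T:free}(ii). Let $\ms J$ be the set of kernels of the actions of $\Gamma$ on the coset spaces of its full subgroups. Then $\NN=\bigcap_{J\in\ms J}J$, and each $\Gamma/J$ is an alternating or symmetric group of some degree $m_J\geq5$. The set $\ms J$ is infinite by Theorem \ref{T:embed}.

Fix $J\in\ms J$. No other member $J'$ of $\ms J$ is contained in $J$, since the proper quotients of $\Gamma/J'$ have order at most $2$. So the image of $J'$ in $\Gamma/J$ contains $\Alt_{m_J}$. The same holds for a finite intersection of such $J'$, because the intersection contains their iterated commutator. By compactness it holds for the intersection of all $J'\neq J$.

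It follows that the closed subgroup $\Gamma/\NN$ of $\prod_J\Gamma/J$ contains each factor $\Alt_{m_J}$, and hence contains their product. The quotient embeds in a product of groups of order $2$. It is finite when $k$ is algebraically closed or finite, since $\Gamma$ is then topologically finitely generated.
\end{pg}

For part (i) we must extend an embedding problem from $\NN$ to $\Gamma$.

\begin{lem}\label{L:extend}
Let $B_0$ be a subgroup of a finite group $B$, and let $\beta_0:G_0\to B_0$ be a surjection of finite groups. There is a surjection of finite groups $\beta:G\to B$ such that $\beta^{-1}(B_0)$ surjects onto $G_0$ compatibly with the maps to $B_0$.
\end{lem}

\begin{proof}
Let $\ms F=\ms F_0*\ms F_1$ be a discrete free group of finite rank, with $\ms F_1$ of rank $|G_0|$. Map $\ms F_0$ onto $B$, and map $\ms F_1$ trivially. By the Kurosh subgroup theorem, the preimage of $B_0$ has the form $\ms F_1*\ms F_2$ with $\ms F_2$ free. Map $\ms F_1$ onto $\Ker\beta_0$, and lift $\ms F_2\to B_0$ to $G_0$. This defines a surjection $\ms F_1*\ms F_2\to G_0$ over $B_0$. Take $G$ to be the quotient of $\ms F$ by the intersection of the conjugates of its kernel.
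\end{proof}

\begin{pg}
The group $\Gamma$ has a countable basis of open subgroups, and so does $\NN$. By Iwasawa's theorem \cite{Iwasawa} (see also \cite[\S24.8]{FJ}), to prove Theorem \ref{T:free}(i) it suffices to show the following: given surjections $\alpha_0:\NN\to B_0$ and $\beta_0:G_0\to B_0$ with $G_0$ finite, there is a surjection $\NN\to G_0$ lifting $\alpha_0$.

Choose an open normal subgroup $V\subset\Gamma$ with $V\cap\NN\subset\Ker\alpha_0$, and let $\alpha:\Gamma\to B=\Gamma/V$ be the projection. Replacing $B_0$ by $\alpha(\NN)$ and $G_0$ by its pullback, we may assume that $B_0\subset B$ and $\alpha_0=\alpha|_\NN$. Let $\beta:G\to B$ be as in Lemma \ref{L:extend}. It is enough to find a surjection $\NN\to\beta^{-1}(B_0)$ lifting $\alpha_0$.

Since $\Delta$ is topologically finitely generated, it has only finitely many open subgroups of index at most $|G|$. Choose an open normal subgroup $V'$ of $\Gamma$, contained in $V$, such that $V'\cap\Delta$ lies in all of them. Apply Theorem \ref{T:embed} to the surjections $\Gamma\to\Gamma/V'$ and $G\times_B\Gamma/V'\to\Gamma/V'$, and project the result to $G$. We obtain a full subgroup $\Gamma'$ of index $m\geq6$, with $|\Alt_{m-1}|>|G|$, and a surjection $\psi:\Gamma'\to G$ lifting $\alpha$ such that
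\begin{equation}\label{E:kernel}
\psi(\Gamma'\cap\Delta\cap V')=\Ker\beta.
\end{equation}
The group $\NN$ is a normal subgroup of $\Gamma'$, so $\psi$ induces a map
$$
\bar\psi:\Gamma'/\NN\to G/\psi(\NN).
$$

Let $\Alt_m\subset\Gamma/\NN$ be the normal subgroup attached in Paragraph \ref{P:product} to the action on $\Gamma/\Gamma'$. It acts transitively on this set, so $\Gamma/\NN=\Alt_m\cdot(\Gamma'/\NN)$. The intersection of the two factors is the simple group $\Alt_{m-1}$, which is killed by $\bar\psi$ because of its order. Hence $\bar\psi$ extends to a homomorphism $\Gamma\to G/\psi(\NN)$. The kernel of the extension meets $\Delta$ in a subgroup of index at most $|G|$, so it contains $\Delta\cap V'$. By (\ref{E:kernel}) this means that $\Ker\beta\subset\psi(\NN)$. Since $\beta\psi(\NN)=B_0$, we conclude that $\psi(\NN)=\beta^{-1}(B_0)$. This completes the proof of Theorem \ref{T:free}.\qed
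\end{pg}

\begin{pg}
It remains to prove Corollary \ref{C:factors}. We may assume that $k$ is algebraically closed, so that $\Gamma=\Delta$. Let $M$ be an infinite closed normal subgroup, and choose a finite quotient $\alpha:\Gamma\to B$ with $|\alpha(M)|>2$. Any given finite simple group is a composition factor of some finite perfect group $R$; for $\Z/\ell$ take the commutator subgroup of $(\Z/\ell)^5\rtimes\Alt_5$. Apply Theorem \ref{T:embed} to the regular wreath product $G=R^B\rtimes B$, taking $\Gamma'$ of index $m$ with $|\Alt_m|>|B|$. Let $J$ be the kernel of the action on $\Gamma/\Gamma'$.

The group $M/(M\cap J)$ is trivial, $\Alt_m$ or $\Sym_m$. So $\alpha(M\cap J)$ has index at most $2$ in $\alpha(M)$, and it is nontrivial. Thus $\psi(M\cap J)$ is a normal subgroup of $G$ containing an element $z$ which moves the factors of $R^B$. For $a,b$ in one factor, the elements $[[z,a],b]$ generate the commutator subgroup of that factor. Hence $\psi(M\cap J)$ contains $R^B$ as a normal subgroup. As $M\cap J$ is open and normal in $M$, every composition factor of $R$ is a composition factor of $M$.\qed
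\end{pg}

\appendix

\section{Covers of surfaces of large genus}

This appendix proves the transitivity statement used in \S\ref{S:push}. For closed surfaces it is due to Livingston \cite{Livingston} and to Dunfield and Thurston \cite[\S6]{DT}. We follow their argument, keeping track of a boundary component.

\begin{pg}\label{P:app}
Let $\Sigma_h$ be the compact oriented surface of genus $h$ with one boundary component, with base point on the boundary. Its fundamental group $F_h$ is free on $a_1,b_1,\dots,a_h,b_h$, and the boundary loop is $\partial=\prod[a_i,b_i]$. Let $\Mod_h$ be the group of isotopy classes of homeomorphisms fixing the boundary pointwise.

Fix a finite group $G$. Write $\Phi\sim\Phi'$ if two homomorphisms $F_h\to G$ lie in the same $\Mod_h$-orbit. Boundary connected sum defines an operation
$$
\oplus:\Hom(F_h,G)\times\Hom(F_{h'},G)\to\Hom(F_{h+h'},G)
$$
which respects $\sim$. Write $(x,x')$ for the homomorphism $F_1\to G$ with $a_1\mapsto x$ and $b_1\mapsto x'$. Put $u=(1,1)$, and let $u^j$ be the sum of $j$ copies of $u$.

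Let $V_{h,j}$ be the oriented $3$-manifold obtained from $\Sigma_h\times[0,1]$ by attaching $j$ one-handles to the upper face. Its upper boundary is $\Sigma_{h+j}$, and its fundamental group is the free product of $F_h$ with one generator for each handle. The homomorphisms $F_{h+j}\to G$ which factor through this group are those of the form
\begin{equation}\label{E:handles}
\Phi\oplus(1,x_1)\oplus\dots\oplus(1,x_j).
\end{equation}
Permuting the handles, or sliding one foot of the last handle along a loop in the rest of the upper boundary, gives a homeomorphism of $V_{h,j}$ which fixes the lower and vertical boundary. Therefore the equivalence class of (\ref{E:handles}) is unchanged if we permute the $x_i$, or if we multiply $x_j$ by an element of the group generated by $\Phi(F_h)$ and $x_1,\dots,x_{j-1}$.
\end{pg}

\begin{lem}\label{L:destab}
If $h\geq2|G|$, then every surjection $\Phi:F_h\to G$ is equivalent to $\Phi_0\oplus u$ for some surjection $\Phi_0:F_{h-1}\to G$.
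\end{lem}

\begin{proof}
First let $\Phi$ be any homomorphism, and suppose that $h\geq|G|$. Choose nonseparating simple based loops $c_1,\dots,c_h$, one in each summand of $\Sigma_h$, and orient them coherently. Then each product $c_{i+1}\cdots c_j$ with $i<j$ is freely homotopic to a nonseparating simple closed curve. Two of the $h+1$ elements $\Phi(c_1\cdots c_j)$, $0\leq j\leq h$, coincide, so $\Phi$ kills such a curve. All nonseparating simple closed curves are equivalent under $\Mod_h$ \cite[\S1.3]{FM}. Hence $\Phi\sim\Phi'\oplus(1,x)$ for some $\Phi'$ and $x$.

If $h\geq2|G|$, we can repeat this $j=|G|$ times, to get
$$
\Phi\sim\Phi''\oplus(1,x_1)\oplus\dots\oplus(1,x_j).
$$
A chain of $|G|+1$ subgroups of $G$ cannot be strictly increasing. So some $x_i$ lies in the group generated by the image of $\Phi''$ and $x_1,\dots,x_{i-1}$. By Paragraph \ref{P:app} we may move it to the last place and replace it by $1$. Thus $\Phi\sim\Phi_0\oplus u$, and $\Phi_0$ has the same image as $\Phi$.
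\end{proof}

\begin{prop}\label{P:stable}
Let $\pi:G\to H$ be a homomorphism of finite groups which is injective on $H_2(-,\Z)$. There is an integer $h_1$ with the following property. If $h\geq h_1$, and if $\Phi,\Phi':F_h\to G$ are surjections with $\pi\Phi=\pi\Phi'$ and $\Phi(\partial)=\Phi'(\partial)$, then $\Phi\sim\Phi'$.
\end{prop}

\begin{proof}
Let $O_h$ be the finite set of equivalence classes of surjections $F_h\to G$. By Lemma \ref{L:destab}, the map $O_h\to O_{h+1}$ given by adding $u$ is surjective for large $h$. The cardinalities of the $O_h$ are then nonincreasing, so the map is bijective for all $h$ from some $h_1$ on. It therefore suffices to prove that $\Phi\oplus u^j\sim\Phi'\oplus u^j$ for some $j$.

Since $\Phi$ and $\Phi'$ agree on $\partial$, they define a homomorphism to $G$ from the fundamental group of the double of $\Sigma_h$. Its composite with $\pi$ factors through the folding map onto the free group $F_h$. Hence the fundamental class of the double maps to zero in $H_2(H,\Z)$, and so also in $H_2(G,\Z)$. Oriented bordism agrees with homology in degree $2$. The double therefore bounds a compact connected oriented $3$-manifold $M$ such that the homomorphism extends to $\pi_1(M)$.

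Regard $M$ as a cobordism from $\Sigma_h$ to $\Sigma_h$ which is a product along the boundary circle. It has a Heegaard splitting, which writes it as the union of two copies of $V_{h,j}$, for some $j$, glued along their upper boundaries. Each copy identifies the middle surface with $\Sigma_{h+j}$, and the two identifications differ by an element of $\Mod_{h+j}$. Restricting $\pi_1(M)\to G$ to the middle surface, we find that
$$
\Phi\oplus(1,x_1)\oplus\dots\oplus(1,x_j)\ \sim\ \Phi'\oplus(1,x_1')\oplus\dots\oplus(1,x_j')
$$
for some $x_i,x_i'\in G$. As $\Phi$ and $\Phi'$ are surjective, Paragraph \ref{P:app} allows us to replace all the $x_i$ and $x_i'$ by $1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Cameron} P.~J. Cameron, \emph{Finite permutation groups and finite simple groups}, Bull. London Math. Soc. \textbf{13} (1981), 1--22.

\bibitem{Atlas} J.~H. Conway, R.~T. Curtis, S.~P. Norton, R.~A. Parker and R.~A. Wilson, \emph{Atlas of finite groups}, Oxford University Press, 1985.

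\bibitem{DM} P. Deligne and D. Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES \textbf{36} (1969), 75--109.

\bibitem{DT} N.~M. Dunfield and W.~P. Thurston, \emph{Finite covers of random $3$-manifolds}, Invent. Math. \textbf{166} (2006), 457--521.

\bibitem{ESS} H. Esnault, M. Shusterman and V. Srinivas, \emph{Finite presentation of the tame fundamental group}, Selecta Math. (N.S.) \textbf{28} (2022), Paper No.~37.

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FJ} M.~D. Fried and M. Jarden, \emph{Field arithmetic}, third edition, Springer, 2008.

\bibitem{FV} M.~D. Fried and H. V\"olklein, \emph{The embedding problem over a Hilbertian PAC-field}, Ann. of Math. \textbf{135} (1992), 469--481.

\bibitem{Frucht} R. Frucht, \emph{Herstellung von Graphen mit vorgegebener abstrakter Gruppe}, Compositio Math. \textbf{6} (1939), 239--250.

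\bibitem{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. \textbf{224}, Springer, 1971.

\bibitem{Hall} P. Hall, \emph{The Eulerian functions of a group}, Quart. J. Math. \textbf{7} (1936), 134--151.

\bibitem{HOPS} D. Harbater, A. Obus, R. Pries and K. Stevenson, \emph{Abhyankar's conjectures in Galois theory: current status and future directions}, Bull. Amer. Math. Soc. \textbf{55} (2018), 239--287.

\bibitem{HS} D. Harbater and K. Stevenson, \emph{Embedding problems and open subgroups}, Proc. Amer. Math. Soc. \textbf{139} (2011), 1141--1154.

\bibitem{HM} Y. Hoshi and S. Mochizuki, \emph{On the combinatorial anabelian geometry of nodally nondegenerate outer representations}, Hiroshima Math. J. \textbf{41} (2011), 275--342.

\bibitem{Iwasawa} K. Iwasawa, \emph{On solvable extensions of algebraic number fields}, Ann. of Math. \textbf{58} (1953), 548--572.

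\bibitem{Kumar} M. Kumar, \emph{Fundamental group in nonzero characteristic}, arXiv:math/0610093; \emph{The fundamental group of affine curves in positive characteristic}, arXiv:0903.4472.

\bibitem{LV} B. Lawrence and A. Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. \textbf{221} (2020), 893--999.

\bibitem{LO} M. Lieblich and M. Olsson, \emph{Generators and relations for the \'etale fundamental group}, arXiv:math/0703139.

\bibitem{Livingston} C. Livingston, \emph{Stabilizing surface symmetries}, Michigan Math. J. \textbf{32} (1985), 249--255.

\bibitem{Melnikov} O.~V. Mel'nikov, \emph{Normal subgroups of free profinite groups}, Math. USSR-Izv. \textbf{12} (1978), 1--20.

\bibitem{PS} A. Pacheco and K.~F. Stevenson, \emph{Finite quotients of the algebraic fundamental group of projective curves in positive characteristic}, Pacific J. Math. \textbf{192} (2000), 143--158.

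\bibitem{PSZ} A. Pacheco, K.~F. Stevenson and P. Zalesskii, \emph{Normal subgroups of the algebraic fundamental group of affine curves in positive characteristic}, Math. Ann. \textbf{343} (2009), 463--486.

\bibitem{RV} D.~P. Roberts and A. Venkatesh, \emph{Hurwitz monodromy and full number fields}, Algebra Number Theory \textbf{9} (2015), 511--545.

\bibitem{Saidi} M. Sa\"idi, \emph{Rev\^etements mod\'er\'es et groupe fondamental de graphe de groupes}, Compositio Math. \textbf{107} (1997), 319--338.

\bibitem{Stevenson} K.~F. Stevenson, \emph{Galois groups of unramified covers of projective curves in characteristic $p$}, J. Algebra \textbf{182} (1996), 770--804.

\bibitem{Tamagawa} A. Tamagawa, \emph{Finiteness of isomorphism classes of curves in positive characteristic with prescribed fundamental groups}, J. Algebraic Geom. \textbf{13} (2004), 675--724.

\bibitem{Zalesskii} P.~A. Zalesskii, \emph{Profinite surface groups and the congruence kernel of arithmetic lattices in $\mathrm{SL}_2(\mathbb R)$}, Israel J. Math. \textbf{146} (2005), 111--123.

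\end{thebibliography}

\end{document}
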